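# Intervals in the skew-shift spectrum: a short proof without large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Krüger proved that the operator $h\Delta+f(\alpha n^2)$, with $f$ analytic, $\alpha$ Diophantine and $h$ small, has large intervals in its spectrum. We give a short, self-contained proof based on the maximum principle. It uses no large deviation estimate and no Diophantine condition. The theorem therefore extends to every irrational $\alpha$ and to polynomial phases of higher degree, with a threshold for $h$ that does not depend on the phase.

## 1. Introduction

Let $f:\mathbb R\to\mathbb R$ be non-constant, $1$-periodic and real-analytic. Let $(\Delta\psi)_n=\psi_{n+1}+\psi_{n-1}$ on $\ell^2(\mathbb Z)$. For $\delta>0$ put
$$\mathcal E_\delta=\{f(y):\ y\in\mathbb R,\ |f'(y)|\ge\delta\}.$$

### Previous results

Krüger [9, Theorem 2.2] proved that, for Diophantine $\alpha$ and $0<h<h_1(\delta,f)$,
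$$\mathcal E_\delta\subseteq\sigma\big(h\Delta+f(\alpha n^2)\big),$$
provided that large deviation estimates hold for the Green's function. He deduced this from a more precise statement [9, Theorem 2.3]: each $E\in\mathcal E_\delta$ is an eigenvalue of $h\Delta+f(y+nx+n(n-1)\alpha)$ for some $x,y$. The large deviation estimates come from Bourgain, Goldstein and Schlag [4] and Bourgain [2]. They impose a second smallness condition on $h$, which depends on $\alpha$. Krüger's theorem extended Bourgain's results [1] on positive measure of the spectrum.

Tao [12] states the same conclusion for higher-dimensional skew-shifts and a full-measure class of Diophantine frequencies, with a threshold independent of the frequency. His argument inserts a different large deviation estimate into Krüger's scheme. Goldstein, Schlag and Voda [7] proved interval spectrum for a class of multi-frequency shift potentials, also by large deviations and elimination of double resonances. I know of no earlier proof of Krüger's theorem that avoids his scheme.

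### Results

**Theorem.** *There are $\varepsilon,C>0$, depending only on $f$, with the following property. Let $\delta>0$, $E\in\mathcal E_\delta$ and $0<h\le\varepsilon\delta^2$, and let $(\theta_n)_{n\in\mathbb Z}$ be any real sequence. Then there are $x,y\in\mathbb R$ and a real sequence $\psi$ such that*
$$h(\psi_{n+1}+\psi_{n-1})+f(y+nx+\theta_n)\psi_n=E\psi_n\qquad(n\in\mathbb Z),\tag{1}$$
*with $\psi_0=1$ and $|\psi_n|\le q^{|n|}$, where $q=C\sqrt h\le\frac14$.*

**Corollary.** *Let $p$ be a real polynomial of degree at least $2$ with irrational leading coefficient. If $0<h\le\varepsilon\delta^2$, then*
$$\mathcal E_\delta\subseteq\sigma\big(h\Delta+f(p(n))\big).$$

The choices $\theta_n=n(n-1)\alpha$ and $p(n)=\alpha n^2$ give both of Krüger's theorems, with $h_1=\varepsilon\delta^2$ and without the Diophantine and large deviation hypotheses. For $f(y)=2\cos 2\pi y$ and small $h$, the Corollary shows that the spectrum contains $[-2+C'h,\,2-C'h]$, where $C'$ is an absolute constant.

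Irrationality cannot be dropped. For rational $\alpha$ the potential $f(\alpha n^2)$ takes finitely many values, and the spectrum lies within $2h$ of them.

### The method

As in [9], we follow a curve $y=\xi(x)$ along which $E$ is an eigenvalue in larger and larger boxes. We also use, as in [3, 9], that $x$ is a fast variable.

The new point is to let $x$ be complex. The curve is then holomorphic, and all the discarded values of $x$ can be recorded as the set where one subharmonic function equals $-4$. At each scale, Lemma 1 finds a smaller disc, centred on the real axis, on which this function can be renormalized to make room for the next exclusion. Nothing has to be summed over the scales. It is therefore enough to bound one product of two determinants from below at one non-real point, where the matrices are diagonally dominant.

This replaces the large deviation theorem, the complexity bound for the bad sets and the elimination of double resonances. The control of eigenvalue separation, the gluing of local curves and the separate initial step of [9] are not needed either. The proof of the Theorem uses only linear algebra and basic complex analysis.

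The use of subharmonicity and complex phases to obtain lower bounds goes back to Herman [8] and Sorets and Spencer [11]. The nested discs are modelled on the nested-interval constructions for lacunary sequences of Pollington [10] and de Mathan [5], and on the potential game of Fishman, Simmons and Urbański [6]. No result of these papers is used.

## 2. A lemma on subharmonic functions

Write $D(a,r)$ for the open disc in $\mathbb C$ with centre $a$ and radius $r$.

**Lemma 1.** *Let $a\in\mathbb R$, and let $w\le0$ be continuous and subharmonic on $D(a,r)$. Suppose that $w(z_0)\ge-1$ for some $z_0$ with $|z_0-a|\le r/10$. Then there is a real $b$ with $|b-a|\le 3r/4$ such that*
$$w(b)\ge-2\qquad\text{and}\qquad w(z)\le w(b)+16\,\frac{|z-b|}{r}\quad\text{for all }z\in D(a,r).$$

*Proof.* We may take $a=0$ and $r=1$. The function
$$\phi(z)=\operatorname{Re}(z^2)+2|\operatorname{Im}z|$$
is harmonic off the real axis. On the unit disc it is $4$-Lipschitz and satisfies $\phi(z)\ge|z|^2$. Also $\phi(z_0)<\frac14$.

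Put $g=w-4\phi$. The set $\{g\ge-2\}$ contains $z_0$ and lies in $\{|z|^2\le\frac12\}$. Hence $g$ attains its maximum at a point $b$ of this set. If $b$ were not real, the maximum principle would give $g\equiv g(b)\ge-2$ on a whole half of the unit disc, which is impossible. So $b$ is real. Finally, $w(b)\ge g(b)\ge-2$, and $g(z)\le g(b)$ gives
$$w(z)-w(b)\le4\big(\phi(z)-\phi(b)\big)\le16|z-b|.\qquad\square$$

## 3. Finite boxes

### Constants

We make no attempt to optimize the constants. By shifting $y$, we may assume that $\theta_0=0$. Fix $\rho\in(0,1]$ such that $f$ is holomorphic near the strip $S=\{|\operatorname{Im}z|\le2\rho\}$. Multiplying $f,h,E,\delta$ by one positive constant, depending only on $f$, we may assume that
$$|f|\le\tfrac14,\qquad|f'|\le1,\qquad|f''|\le1\qquad\text{on }S.$$

There is $c\in(0,\frac14]$, depending only on $f$, such that for every $E\in f(\mathbb R)$ some $t\in[c,\rho]$ satisfies
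$$|f(z)-E|\ge2c\qquad\text{whenever }\ 10^{-4}t\le|\operatorname{Im}z|\le t.\tag{2}$$
Indeed, for each $E_*\in f(\mathbb R)$ the function $f-E_*$ has finitely many zeros in $S$ modulo $1$. For small $t$ it has none in the band in (2), so $|f-E_*|$ has a positive minimum there. Half of this minimum is a lower bound for $|f-E|$ in the same band for all $E$ near $E_*$. Finitely many such neighbourhoods cover $f(\mathbb R)$, which gives $c$.

Now fix $E=f(y_0)$ with $y_0\in\mathbb R$ and $|f'(y_0)|\ge\delta$, and fix $t$ as in (2). Note that $\delta\le1$. Put $q=2c^{-3400}\sqrt h$. Our only smallness assumption is
$$q\le c^{1602}\,\delta,\tag{3}$$
which has the form $h\le\varepsilon\delta^2$. It implies
$$2h\le q\le c,\qquad q\le\delta/4,\qquad q\le t/40000.$$

### Determinants

For $j\ge0$ let
$$N_j=100^j,\qquad r_j=t/N_j,\qquad W_j=\{(x,y)\in\mathbb C^2:\ |\operatorname{Im}x|<r_j,\ |\operatorname{Im}y|<t\}.$$
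For $|n|<N_j$, the function
$$v_n(x,y)=f(y+nx+\theta_n)-E$$
is holomorphic on $W_j$ and satisfies $|v_n|\le\frac12$ there. Let $A_j(x,y)$ be the symmetric tridiagonal matrix, indexed by $|n|<N_j$, with diagonal entries $v_n$ and off-diagonal entries $h$.

Let $P(a,b)$ be the determinant of the block indexed by $a<n<b$, with $P(a,a+1)=1$. Each row has $\ell^1$-norm at most $1$, so
$$|P(a,b)|\le1\qquad\text{on }W_j,\quad\text{for }-N_j\le a<b\le N_j.\tag{4}$$
For $j\ge1$ define
$$M_j=\lfloor N_j/400\rfloor,\qquad Q_j=P(M_j,N_j)\,P(-N_j,-M_j).$$
Thus $Q_j$ is holomorphic on $W_j$, and $|Q_j|\le1$.

**Lemma 2.** *If $r_j/20\le|\operatorname{Im}x|\le r_j/10$ and $|\operatorname{Im}y|\le q$, then $|Q_j(x,y)|\ge c^{2N_j}$.*

*Proof.* For $M_j<|n|<N_j$ we have $t/8000\le|\operatorname{Im}(nx)|\le t/10$. Since $q\le t/40000$, the point $y+nx+\theta_n$ lies in the band in (2). Hence $|v_n|\ge2c$.

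Let $P(a,b)$ be either factor of $Q_j$, and put $P_k=P(a,a+k+1)$. Then
$$P_0=1,\qquad P_1=v_{a+1},\qquad P_k=v_{a+k}P_{k-1}-h^2P_{k-2}.$$
Since $h\le c$, induction gives $|P_k|\ge(2c-h^2/c)|P_{k-1}|\ge c|P_{k-1}|$ for $1\le k<b-a$. So $|P(a,b)|\ge c^{N_j}$. $\square$

### Reduction to one scalar equation

Call $(x,y)\in W_j$ **$j$-good** if
$$|Q_i(x,y)|>c^{17N_i}\qquad\text{for }1\le i\le j.$$
This is an open condition, and every point of $W_0$ is $0$-good. Let $e_n$ denote the standard basis vectors.

**Lemma 3.** *At each $j$-good point there are a unique vector $\psi^{(j)}$ and a unique number $F_j$ such that*
$$A_j\psi^{(j)}=F_je_0,\qquad\psi^{(j)}_0=1.$$
*They are holomorphic in $(x,y)$ and real for real $(x,y)$. Moreover:*

*(a) $|\psi^{(j)}_n|\le q^{|n|}$;*

*(b) $|\partial_yF_j-f'(y_0)|\le\delta/2$ if $|y-y_0|\le q$;*

*(c) $|F_{j+1}-F_j|\le q^{2N_j}$ at $(j+1)$-good points.*

*Proof.* We extend vectors by zero to $|n|\ge N_j$. Suppose that $(A_j\psi)_n=0$ for $0<|n|<N_j$. We claim that
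$$|\psi_n|\le q^{|n|}\|\psi\|_\infty.\tag{5}$$
By symmetry it suffices to treat $0<n<N_j$. Let $i$ be the largest index in $\{1,\dots,j\}$ with $N_i\le200n$. Put $a=M_i$ and $b=N_i$. Then $0\le a\le n/2$. If $i<j$, then $b>2n$. If $i=j$, then $b>n$ and $\psi_b=0$. Cramer's rule on the block between $a$ and $b$ gives
$$P(a,b)\,\psi_n=(-h)^{n-a}P(n,b)\,\psi_a+(-h)^{b-n}P(a,n)\,\psi_b.$$
By (4), the right side has modulus at most $2h^{n/2}\|\psi\|_\infty$. Also $|P(a,b)|\ge|Q_i|>c^{17N_i}\ge c^{3400n}$. The definition of $q$ now gives (5).

Since $q<1$, (5) forces $\|\psi\|_\infty=|\psi_0|$. In particular, $\psi_0=0$ implies $\psi=0$. So the square linear system that determines $(\psi_n)_{0<|n|<N_j}$ from $\psi_0$ is invertible. This gives existence, uniqueness, holomorphy, reality and (a).

For (b) and (c) we use that $A_j$ is symmetric for the bilinear pairing $\sum_n\varphi_n\psi_n$. Differentiate $A_j\psi^{(j)}=F_je_0$ in $y$ and pair with $\psi^{(j)}$. Since $\partial_y\psi^{(j)}_0=0$, we get
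$$\partial_yF_j=\sum_{|n|<N_j}f'(y+nx+\theta_n)\,\big(\psi^{(j)}_n\big)^2.$$
The term $n=0$ is $f'(y)$, which is within $q$ of $f'(y_0)$. The other terms total at most $2q^2/(1-q^2)\le q$ in modulus. As $2q\le\delta/2$, this proves (b).

Finally, with $N=N_j$,
$$A_{j+1}\psi^{(j)}=F_je_0+h\psi^{(j)}_{N-1}e_N+h\psi^{(j)}_{1-N}e_{-N}.$$
Pairing with $\psi^{(j+1)}$ gives
$$F_{j+1}=F_j+h\psi^{(j)}_{N-1}\psi^{(j+1)}_N+h\psi^{(j)}_{1-N}\psi^{(j+1)}_{-N}.$$
By (a), $|F_{j+1}-F_j|\le2hq^{2N-1}\le q^{2N}$. $\square$

### Following a zero of $F_j$

A **$j$-branch** on an open set $\Omega\subseteq\mathbb C$ is a holomorphic function $\xi$ on $\Omega$, real on $\Omega\cap\mathbb R$, such that for each $x\in\Omega$:

- if $|y-\xi(x)|\le q^{N_j}$, then $|y-y_0|\le q$ and $(x,y)$ is $j$-good;
- $F_j(x,\xi(x))=0$.

Since $F_0=f(y)-E$, the constant $y_0$ is a $0$-branch on $D(0,r_0)$.

**Lemma 4.** *Let $\xi$ be a $j$-branch on $\Omega\subseteq\{|\operatorname{Im}x|<r_{j+1}\}$. If $|Q_{j+1}(x,\xi(x))|>c^{16N_{j+1}}$ on $\Omega$, then there is a $(j+1)$-branch on $\Omega$.*

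*Proof.* Put $s=q^{N_j}$, and let $x\in\Omega$. Since $|Q_{j+1}|\le1$ on $W_{j+1}$, Cauchy's estimate gives $|\partial_yQ_{j+1}|\le2/t$ for $|\operatorname{Im}y|\le q$. So for $|y-\xi(x)|\le s$, by (3) and $t\ge c$,
$$|Q_{j+1}(x,y)-Q_{j+1}(x,\xi(x))|\le\frac{2s}{t}\le2c^{1602N_j-1}\le\tfrac12c^{16N_{j+1}}.$$
Hence all these points $(x,y)$ are $(j+1)$-good.

On the disc $|y-\xi(x)|\le s$ consider
$$T_x(y)=y-F_{j+1}(x,y)/f'(y_0).$$
Lemma 3(b) gives $|T_x'|\le\frac12$, and Lemma 3(c) gives $|T_x(\xi(x))-\xi(x)|\le s^2/\delta\le s/4$. So $T_x$ is a contraction of the disc $|y-\xi(x)|\le s/2$ into itself.

The iterates $T_x^k(\xi(x))$ are holomorphic in $x$, are real for real $x$, and converge uniformly on $\Omega$. Their limit $\hat\xi$ satisfies $F_{j+1}(x,\hat\xi(x))=0$ and $|\hat\xi-\xi|\le s/2$. Since $q^{N_{j+1}}\le s/2$, it is a $(j+1)$-branch. $\square$

## 4. Proof of the Theorem

We construct nested discs $D_j=D(x_j,r_j)$ with real centres, and continuous subharmonic functions $w_j:D_j\to[-4,0]$, such that:

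**(A)** $w_j(z_j)\ge-1$ for some $z_j$ with $|z_j-x_j|\le r_j/10$;

**(B)** there is a $j$-branch $\xi_j$ on $\Omega_j=\{x\in D_j:\ w_j(x)>-4\}$.

Start with $x_0=z_0=0$, $w_0\equiv0$ and $\xi_0\equiv y_0$. Suppose that stage $j$ has been constructed.

**Step 1: pass to a smaller disc.** Apply Lemma 1 to $w_j$, and call the resulting real point $x_{j+1}$. Then $w_j(x_{j+1})\ge-2$. Since $r_{j+1}=r_j/100$, the disc $D_{j+1}=D(x_{j+1},r_{j+1})$ lies in $D_j$, and $w_j\le w_j(x_{j+1})+0.16$ on it. On $D_{j+1}$ define the subharmonic function
$$\tilde w=2\big(w_j-w_j(x_{j+1})\big)-\tfrac13.$$
It satisfies
$$\tilde w\le0,\qquad\tilde w(x_{j+1})=-\tfrac13,\qquad\tilde w<-4\ \text{ on }D_{j+1}\setminus\Omega_j.\tag{6}$$

On the circle $|z-x_{j+1}|=r_{j+1}/10$, the mean of $\tilde w$ is at least $-\frac13$. The arcs where $|\operatorname{Im}z|\ge r_{j+1}/20$ make up two thirds of this circle. Since $\tilde w\le0$, these arcs contain a point $z_{j+1}$ with
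$$\tilde w(z_{j+1})\ge-\tfrac12.$$
By (6), $z_{j+1}\in\Omega_j$.

**Step 2: add the next determinant.** On $D_{j+1}\cap\Omega_j$ put
$$u(x)=\frac{\log|Q_{j+1}(x,\xi_j(x))|}{4N_{j+1}\log(1/c)}\in[-\infty,0].$$
This is a positive multiple of the logarithm of the modulus of a holomorphic function. Since $|\operatorname{Im}\xi_j|\le q$, Lemma 2 gives
$$u(z_{j+1})\ge-\tfrac12.$$
Define
$$w_{j+1}=\begin{cases}\max(\tilde w+u,\,-4)&\text{on }D_{j+1}\cap\Omega_j,\\[2pt]-4&\text{on }\{x\in D_{j+1}:\ \tilde w(x)<-4\}.\end{cases}$$
By (6), these two open sets cover $D_{j+1}$. The two formulas agree on the overlap because $u\le0$. Each formula defines a continuous subharmonic function with values in $[-4,0]$, so the same is true of $w_{j+1}$.

Property (A) holds because $w_{j+1}(z_{j+1})\ge-\frac12-\frac12$. If $w_{j+1}(x)>-4$, then $x\in\Omega_j$ and $u(x)>-4$, that is,
$$|Q_{j+1}(x,\xi_j(x))|>c^{16N_{j+1}}.$$
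Lemma 4, applied to $\xi_j$ on $\Omega_{j+1}$, gives (B). This completes the induction.

**Step 3: take a limit.** For each $j$, the real point $x_{j+1}$ lies in $\Omega_j$. So $(x_{j+1},\xi_j(x_{j+1}))$ is a real $j$-good point at which $F_j=0$. At this point, the real vector $\psi^{(j)}$ of Lemma 3 satisfies (1) for all $|n|<N_j$, with $\psi^{(j)}_0=1$ and $|\psi^{(j)}_n|\le q^{|n|}$.

These points lie in $[-t,t]\times[y_0-q,y_0+q]$. Pass to a subsequence along which the points converge and each coordinate of $\psi^{(j)}$ converges. The limits $x,y,\psi$ satisfy (1) for all $n$, with $\psi_0=1$ and $|\psi_n|\le q^{|n|}$. $\blacksquare$

## 5. Proof of the Corollary

For $p(n)=\alpha n^2$ this is the usual argument from minimality of the skew-shift. For general $p$ we use two classical results of Weyl [13]:

- A non-constant real polynomial with irrational leading coefficient is equidistributed modulo $1$ along the positive integers.
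- A sequence in $\mathbb R^d/\mathbb Z^d$ is equidistributed if every non-trivial integer combination of its coordinates is equidistributed modulo $1$.

Let $E\in\mathcal E_\delta$, and take $x,y,\psi$ from the Theorem with $\theta_n=p(n)$. Let $p$ have degree $d\ge2$ and leading coefficient $\alpha$, and write
$$p(m+n)=\alpha n^d+\sum_{k=0}^{d-1}p_k(m)\,n^k.$$
The polynomial $p_k$ has degree $d-k$ and leading coefficient $\binom dk\alpha$. Every non-trivial integer combination of $p_0,\dots,p_{d-1}$ is therefore non-constant with irrational leading coefficient. Hence the points $(p_0(m),\dots,p_{d-1}(m))$ are dense in $\mathbb R^d/\mathbb Z^d$.

Since $d\ge2$, the polynomial $p(n)+nx+y$ also has leading term $\alpha n^d$. So there are integers $m_i$ such that, for every $n$,
$$p(m_i+n)\to p(n)+nx+y\pmod1.$$
Put $H=h\Delta+f(p(n))$. By (1) and dominated convergence,
$$\|(H-E)\,\psi_{\,\cdot-m_i}\|^2=\sum_n\big|f(p(m_i+n))-f(p(n)+nx+y)\big|^2\,\psi_n^2\longrightarrow0.$$
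The translates $\psi_{\,\cdot-m_i}$ have norm at least $1$, so $E\in\sigma(H)$. $\blacksquare$

## References

1. J. Bourgain, *On the spectrum of lattice Schrödinger operators with deterministic potential*, I and II, J. Anal. Math. **87** (2002), 37–75, and **88** (2002), 221–254.
2. J. Bourgain, *Estimates on Green's functions, localization and the quantum kicked rotor model*, Ann. of Math. **156** (2002), 249–294.
3. J. Bourgain and M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. **152** (2000), 835–879.
4. J. Bourgain, M. Goldstein and W. Schlag, *Anderson localization for Schrödinger operators on $\mathbb Z$ with potentials given by the skew-shift*, Comm. Math. Phys. **220** (2001), 583–621.
5. B. de Mathan, *Numbers contravening a condition in density modulo 1*, Acta Math. Acad. Sci. Hungar. **36** (1980), 237–241.
6. L. Fishman, D. Simmons and M. Urbański, *Diophantine approximation and the geometry of limit sets in Gromov hyperbolic metric spaces*, Mem. Amer. Math. Soc. **254** (2018).
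7. M. Goldstein, W. Schlag and M. Voda, *On the spectrum of multi-frequency quasiperiodic Schrödinger operators with large coupling*, Invent. Math. **217** (2019); arXiv:1708.09711.
8. M. Herman, *Une méthode pour minorer les exposants de Lyapounov et quelques exemples montrant le caractère local d'un théorème d'Arnold et de Moser sur le tore de dimension 2*, Comment. Math. Helv. **58** (1983), 453–502.
9. H. Krüger, *The spectrum of skew-shift Schrödinger operators contains intervals*, J. Funct. Anal. **262** (2012), 773–810. Theorem numbers refer to the preprint *On the spectrum of skew-shift Schrödinger operators*, arXiv:1009.0913.
10. A. D. Pollington, *On the density of sequence $\{n_k\xi\}$*, Illinois J. Math. **23** (1979), 511–515.
11. E. Sorets and T. Spencer, *Positive Lyapunov exponents for Schrödinger operators with quasi-periodic potentials*, Comm. Math. Phys. **142** (1991), 543–566.
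12. K. Tao, *Non-perturbative positive Lyapunov exponent of Schrödinger equations and its applications to the skew-shift*, arXiv:1712.07900.
13. H. Weyl, *Über die Gleichverteilung von Zahlen mod. Eins*, Math. Ann. **77** (1916), 313–352.
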